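\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\renewcommand{\Re}{\mathop{\rm Re}\nolimits}
\renewcommand{\Im}{\mathop{\rm Im}\nolimits}
\newcommand{\dist}{\mathop{\rm dist}\nolimits}
\newcommand{\Lip}{\mathop{\rm Lip}\nolimits}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\OO}{{\cal O}}
\newcommand{\BB}{{\cal B}}
\newcommand{\GG}{{\cal G}}
\newcommand{\hh}{{\mathsf h}}
\newcommand{\nn}{{\mathsf n}}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{The quasi-ergodic hypothesis for\\ Hamiltonian perturbations of KdV}
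\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the periodic KdV equation with a Hamiltonian perturbation,
$u_t=-u_{xxx}+6uu_x+f(\p_x^{-1}u)-\int f(\p_x^{-1}u)\,dx$, where $f$ is a
Lipschitz function, for example $f=\e\sin$. We show that it defines a
continuous flow in $H^{-1}_0$. This is the largest Sobolev space in which KdV
is well posed, and KdV foliates it by compact invariant tori. Next we prove that
for every non-affine $f$, however small, the perturbed flow is topologically
weakly mixing. So a generic trajectory is dense in the whole phase space, all
continuous integrals of motion are constant, and solutions with smooth initial
data travel between neighbourhoods of any prescribed KdV tori. The proof shows
that high Birkhoff modes of arbitrarily small total norm can store a control of
any duration, which then steers the low modes.
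\end{abstract}

\tableofcontents

\setcounter{section}{-1}

\section{Introduction}\label{s0}

By a theorem of J.~Vey \cite{V}, a finite-dimensional analytic Hamiltonian
system with a complete set of commuting integrals near a non-degenerate elliptic
equilibrium becomes, in suitable symplectic coordinates, a system of rotations.
Kuksin and Perelman \cite{KuP} carried this theorem to infinite dimensions and
applied it to the periodic KdV equation. Their aim was to obtain coordinates in
which one can study perturbations of KdV. A basic question about perturbations
of an integrable system is the {\it quasi-ergodic hypothesis}: does a small
non-integrable perturbation create trajectories which are dense in the part of
the phase space allowed by the obvious conservation laws? In this work we give
a positive answer for an explicit class of perturbations of KdV.

Let $\T=\R/2\pi\Z$ and let $H^s_0$ be the Sobolev space of real functions on
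$\T$ with zero mean value.\footnote{All integrals over tori are taken with
respect to the Haar probability measure.} Consider the equation
\begin{equation}\label{eq}
u_t=-u_{xxx}+6uu_x+\Pi f(\p_x^{-1}u),\qquad x\in\T,\qquad \int u\,dx=0.
\end{equation}
Here $f:\R\to\R$ is globally Lipschitz, $\p_x^{-1}u$ is the primitive with zero
mean, and $\Pi F=F-\int F\,dx$. The equation is autonomous, translation
invariant and Hamiltonian, with the hamiltonian
$$
\int\Big(\frac12u_x^2+u^3+V(\p_x^{-1}u)\Big)dx,\qquad V'=-f.
$$
For $f=\e\sin$ the function $\phi=\p_x^{-1}u$ satisfies the KdV--sine-Gordon
equation
$$
\phi_{xt}+\phi_{xxxx}-6\phi_x\phi_{xx}=\e\,\Pi\sin\phi .
$$
Equations of this type describe long waves in an anharmonic chain on a weak
periodic substrate, cf.~\cite{KKS}.

For $f=0$ equation \eqref{eq} is KdV. It is well posed in $H_0^{-1}$
\cite{KT,KV} and in no larger Sobolev space \cite{Mo}. The space $H_0^{-1}$ is
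foliated by its compact invariant tori, which we call the {\it KdV tori}, and
all solutions are almost periodic in time \cite{KMT,KT}. The two obvious
integrals of \eqref{eq}, the $L_2$-norm and the hamiltonian, are not defined on
this space. Our main result is the following theorem.

\begin{theorem}\label{tA}
For any Lipschitz function $f$ equation \eqref{eq} defines a continuous flow
$\{S^t,\ t\in\R\}$ in $H_0^{-1}$. If $f$ is not affine, then this flow is
topologically weakly mixing. That is, for any non-empty open sets
$U_1,\dots,U_k$, $U'_1,\dots,U'_k$ there are arbitrarily large $T$ such that
$S^TU_j\cap U'_j\ne\emptyset$ for all $j$. In particular, for all $u$ in a dense
$G_\delta$-set both half-trajectories $\{S^tu,\ \pm t\ge0\}$ are dense in
$H_0^{-1}$.
\end{theorem}

The theorem involves no genericity assumption on the perturbation. It applies to
$f=\e\sin$ for every $\e\ne0$. A more precise statement is given in
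Section~\ref{s1} and is proved in Section~\ref{s5}. In Section~\ref{s2} we
derive from it that the integrable structure of KdV in $H_0^{-1}$ is destroyed
completely.

\begin{theorem}\label{tB}
Let $f$ be Lipschitz and not affine. Then

a) every continuous integral of motion on $H_0^{-1}$ is constant, and so is every
analytic integral of motion defined on a ball of $H_0^{-1}$ centred at the
origin;

b) for any KdV tori ${\cal T}_1,\dots,{\cal T}_k$ and any $\eta>0$ there is a
smooth function whose trajectory passes through the $\eta$-neighbourhoods of
these tori in the given order;

c) no non-empty bounded subset of $H_0^{-1}$ is Lyapunov stable. In particular,
the equilibrium $u=0$ is unstable.
\end{theorem}

Assertion a) says that no analytic germ of an integral is left to which a theorem
of Vey's type could be applied in $H_0^{-1}$. Assertion b) is Arnold diffusion
along an arbitrary itinerary.

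The rigorous theory of Hamiltonian perturbations of KdV has so far been mostly a
theory of stability, see the survey \cite{HK}. Most finite-gap tori persist
\cite{K,KaP,BBM}, and solutions stay for a long time near such tori
\cite{KMo,H} or near the origin \cite{BG}. For nearly integrable systems in
finite dimensions, instability was discovered by Arnold \cite{A}. See \cite{KZ}
for the modern theory, and \cite{He,FS} for the problem of dense orbits and for
specially constructed examples. For Hamiltonian PDEs, solutions which transfer
energy along selected chains of modes were constructed in \cite{CKSTT} and in
many later works, e.g.\ in \cite{GGMP}. We know of no earlier result that gives a
dense trajectory for a Hamiltonian perturbation of KdV.

Let us describe the mechanism. A Birkhoff mode with number $k\gg1$ and
$H^{-1}$-amplitude $r$ has action $kr^2$, and the KdV nonlinearity shifts its
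frequency by about $-6kr^2$. As $k\to\infty$ the perturbation cannot change $r$
on a bounded time interval, while a negligible change of the initial value of $r$
tunes the frequency at will. So the mode becomes a rotator with an arbitrary
initial velocity (Sections~\ref{s4} and~\ref{s6}). Many weak rotators whose
numbers form an arithmetic progression add up to a theta sum. The distribution of
values of a theta sum is not Gaussian, and the low modes feel the difference
through $f$. We choose the initial phases and velocities at random, with a
suitable law, and make this difference follow a prescribed function of time on an
interval of any length. Finitely many additional resonant rotators make it depend
on $x$. The result is a control acting on the low modes. It has to be small in
$H^1(\R_t)$, but Poincar\'e recurrence allows us to reach any target with such
controls.

Several ingredients are borrowed. We use the Birkhoff coordinates of Kappeler and
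his collaborators, and write the perturbed equation in them as in \cite{KPi}. The
a priori estimate in Section~\ref{s3} uses the perturbation determinant of
Killip, Vi\c{s}an and Zhang \cite{KVZ,KV}. Heavy tails of theta sums are known
from \cite{JH,Ma,CM}. Combining recurrence with small controls is a classical
idea of control theory \cite{Lo}, and recurrence was used for Arnold diffusion in
\cite{GT,GLS}.

The topology of $H_0^{-1}$ is essential for our results. Theorem~\ref{tA} is false
in $H_0^0$, where the norm is conserved, and we do not know whether the flow is
transitive on the spheres of that space. Some assumption on $f$ is needed as
well, since a constant $f$ gives KdV. The only case left open is that of a
non-constant affine $f$, which is the Ostrovsky equation.

\section{The main theorem}\label{s1}

The norm in $H^s_0$ is $\|u\|_s^2=\sum_{n\ne0}|n|^{2s}|\hat u_n|^2$. By $h^s$ we
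denote the space of complex sequences $z=(z_n,\ n\ge1)$ with the norm
$|z|_s^2=2\sum n^{2s}|z_n|^2$, regarded as a real Hilbert space. We abbreviate
$$
h^\pm=h^{\pm1/2},\qquad |\cdot|_\pm=|\cdot|_{\pm1/2},\qquad I_n=|z_n|^2.
$$
Products of sequences are taken componentwise, $1_n$ is the $n$-th basis vector,
and $\C^M$ is identified with the span of $1_1,\dots,1_M$. We need the following
known facts, rescaled to the period $2\pi$.

\begin{theorem}\label{tK}
There is a map $\Psi$ with $\Psi(0)=0$ and $d\Psi(0)u=(n^{-1/2}\hat u_n)$ which
has the following properties.
\begin{itemize}
\item[i)] For each integer $m\ge-1$ it is a real-analytic diffeomorphism
$H_0^m\to h^{m+1/2}$. It transforms a Hamiltonian vector field $\p_x\nabla G$ to
$(i\,\p G/\p\bar z_n)$.
\item[ii)] $|\Psi(u)|_+=\|u\|_0$, and even functions are mapped to real
sequences. The Hill discriminant of $-\p_x^2+u$ depends only on the actions $I_n$.
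\item[iii)] The KdV hamiltonian equals $\sum n^3I_n+H^*(I)$, and KdV takes the
form $\dot z_n=i\om_nz_n$, where $\om_n=n^3+\om_n^*$ and
$\om_n^*=\p H^*/\p I_n$. The map $z\mapsto(\om_n^*/n,\ n\ge1)$ extends to a
real-analytic map $h^-\to l_\infty$.
\item[iv)] For each integer $m\ge0$ the map $\Psi-d\Psi(0)$ is real-analytic from
$H_0^m$ to $h^{m+3/2}$.
\end{itemize}
\end{theorem}

For i) and ii) see \cite{KaP,KMT}.\footnote{For an even potential the Dirichlet
eigenvalues lie at the ends of the gaps, so all the angles defined in \cite{KaP}
are multiples of $\pi$. This normalisation is also recorded in the introduction
to \cite{KuP}.} The last assertion of iii) follows from
\cite[Theorem~3.6(i)]{KM}. Property iv) was found in \cite{KuP} for a local
Birkhoff map and was proved for $\Psi$ in \cite{KST}. Since
$\frac12\|u\|_0^2=\sum nI_n$ generates translations, the shift
$u\mapsto u(\cdot+\tau)$ acts as $z_n\mapsto e^{in\tau}z_n$. A function $u$ is
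called {\it finite-gap} if $\Psi(u)$ has finite support. Such functions are smooth.

Let us set $\phi(z)=\p_x^{-1}\Psi^{-1}(z)$. This is an analytic map
$h^-\to L_2(\T)$. For a real function $F\in L_2(\T)$ put
$$
\big(A(z)F\big)_n=-i\int F\,\frac{\p\phi(z)}{\p\bar z_n}\,dx .
$$
Up to the factor $-i$, the operator $A(z)$ is the transpose of $d\phi(z)$. So it
is bounded from $L_2$ to $h^+$ and depends analytically on $z\in h^-$. Applying
i) to the hamiltonian $-\int F\p_x^{-1}u\,dx$ and differentiating the identity in
ii), we get for $z=\Psi(u)$
\begin{equation}\label{A}
A(z)F=d\Psi(u)\Pi F,\qquad\quad
\langle z,A(z)F\rangle_{h^+}=\int uF\,dx\quad\text{if }z\in h^+ .
\end{equation}
Hence \eqref{eq} takes the form
\begin{equation}\label{eqz}
\dot z=i\om(z)z+A(z)f(\phi(z)).
\end{equation}
A {\it solution} of this or of a similar system is a continuous curve in $h^-$
whose components satisfy the equations.

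\begin{theorem}\label{tW}
Let $f$ be Lipschitz. Then for any initial value in $h^-$ system \eqref{eqz} has
a unique solution, defined for all $t\in\R$. The corresponding flow $S^t$ in
$H_0^{-1}$ is continuous in $(t,u)$. It preserves the space $H_0^0$ and its norm,
and its trajectories in $H_0^0$ satisfy \eqref{eq} in the sense of distributions.
If $f$ is smooth, then smooth initial data give smooth solutions.
\end{theorem}

So for smooth $f$ the flow $S^t$ is the unique continuous extension of the
classical one. Theorem~\ref{tW} is proved in Section~\ref{s3}. Now we can state
the main theorem.

\begin{theorem}\label{tM}
Let $f$ be Lipschitz and not affine. Let $(v_j,v_j')$, $1\le j\le k$, be pairs
of functions in $H_0^0$, and let $R>\max_j(\|v_j\|_0+\|v_j'-v_j\|_0)$. Then for
any $\eta>0$ there exist arbitrarily large $T$ and finite-gap functions $u_j$
such that
\begin{equation}\label{main}
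\begin{gathered}
\|u_j-v_j\|_{-1}<\eta,\qquad \|S^Tu_j-v_j'\|_{-1}<\eta,\\
\dist_{H^{-1}_0}\big(S^tu_j,\{\|u\|_0\le R\}\big)<\eta\quad\text{for }0\le t\le T.
\end{gathered}
\end{equation}
\end{theorem}

\noindent{\it Remarks.} 1) The functions $u_j$ which we construct are large in
$H_0^0$. Their high modes supply the momentum and the energy which the low modes
gain or lose. So the theorem does not conflict with KAM and stability results in
smoother spaces.

2) The proof uses the Poincar\'e recurrence theorem and gives no upper bound for
the first time at which \eqref{main} can be achieved.

\section{Application to the long-time behaviour}\label{s2}

Here we derive the theorems of the Introduction from Theorems~\ref{tW}
and~\ref{tM}.

\begin{proof}[Proof of Theorem~\ref{tA}]
Since $H_0^0$ is dense in $H_0^{-1}$, weak mixing follows from \eqref{main}. Let
$\{U_j\}$ be a countable base of non-empty open sets. For all $j,k$ the sets
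$\bigcup_{t\ge k}S^{-t}U_j$ and $\bigcup_{t\ge k}S^{t}U_j$ are open and dense. By
the Baire theorem their intersection is a dense $G_\delta$-set. The trajectory of
any of its points visits each $U_j$ at arbitrarily large positive and negative
times.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tB}]
A continuous function which is constant on a dense trajectory is constant. Let
$G$ be continuous on the ball $\{\|u\|_{-1}<R_0\}$ and constant on each segment
of a trajectory which lies in this ball. Apply Theorem~\ref{tM} to a pair $(0,v')$
with $\|v'\|_0<R<R_0$. For small $\eta$ the trajectory stays in the ball, and
letting $\eta\to0$ we get $G(v')=G(0)$. If $G$ is analytic, then it is constant on
each ray from the origin which lies in $H_0^0$. By density it is constant. This
proves a).

The trajectories found in the previous proof have the property required in b).
This property is open with respect to the initial data, so some smooth function
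has it. Finally, every open set contains a point with an unbounded forward
trajectory, which gives c).
\end{proof}

\section{Properties of equations in Birkhoff coordinates}\label{s3}

We call a set $K\subset h^-$ {\it admissible} if it is compact and convex, and
together with $z$ contains each $z'$ such that $|z_n'|\le|z_n|$ for all $n$.
Closed balls of $h^+$ centred at the origin are admissible. Any compact set lies
in an admissible one, of the form $\{\sum c_nn^{-1}|z_n|^2\le C\}$ with
$c_n\to\infty$. By $\OO_\delta(K)$ we denote the open $\delta$-neighbourhood of
$K$ in $h^-$.

\begin{lemma}\label{lB}
For any admissible $K$ there are $\delta\in(0,\frac12)$ and $C$ such that $\phi$
and all the functions $\om_n^*/n$ extend holomorphically to the complex
$3\delta$-neighbourhood of $K$ and are bounded there by $C$. Moreover, for
$z,z'\in\OO_{2\delta}(K)$ we have
\begin{equation}\label{freq}
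|\om_n(z)-\om_n(z')|\le C\sum_j\min\Big(\frac nj,\frac jn\Big)
\big||z_j|^2-|z_j'|^2\big| .
\end{equation}
\end{lemma}

In particular, $\phi$, $A$ and $\om_n^*/n$ are bounded and Lipschitz on
$\OO_{2\delta}(K)$.

\begin{proof}
The first assertion follows from Theorem~\ref{tK} and compactness. Let $z$ have
finite support. As a function of a real variable $s=z_j$, the frequency $\om_n$ is
even, and $|\p_s^2\om_n|\le Cn|1_j|_-^2=2Cn/j$ by the Cauchy estimate. Therefore
$|\p\om_n/\p I_j|\le Cn/j$. The matrix $(\p\om_n/\p I_j)$ is the Hessian of $H^*$,
so the same bound holds with $n$ and $j$ interchanged. Now integrate along the
segment which joins the sequences $(|z_j|)$ and $(|z_j'|)$. It lies in
$\OO_{2\delta}(K)$ and each $I_j$ is monotone on it. This gives \eqref{freq} for
sequences with finite support, and the general case follows by truncation.
\end{proof}

Let $\OO=\OO_\delta(K)$. The high modes will modify the frequencies of the low
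ones, so we need a class of maps which is wider than $\{\om\}$.

\begin{definition}
A sequence $\varpi=(\varpi_n)$ of real functions on $\OO$ is called a {\it
frequency map} if it satisfies \eqref{freq} and the bound
$|\varpi_n-n^3|\le Cn$, and if for each $M$ the vector field $i\varpi(z)z$ is
smooth and Hamiltonian on $\OO\cap\C^M$.
\end{definition}

By \eqref{freq} a frequency map depends only on the actions, each $\varpi_n$ is
Lipschitz on $\OO$, and for both choices of the sign
\begin{equation}\label{freq2}
\sup_n|\varpi_n(z)-\varpi_n(z')|\le C\big(|z|_\pm+|z'|_\pm\big)|z-z'|_\mp .
\end{equation}
Consider the system
\begin{equation}\label{gen}
\dot z=i\varpi(z)z+Y(t,z),
\end{equation}
where $Y:\R\times\OO\to h^+$ is continuous, bounded, and Lipschitz in $z\in h^-$.
If $z'$ solves a similar system with data $\varpi',Y'$, then for almost all $t$
\begin{equation}\label{diff}
\frac d{dt}|z_n-z_n'|\le|\varpi_n(z)-\varpi_n'(z')|\,|z_n|+|Y_n(t,z)-Y_n'(t,z')| .
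\end{equation}

\begin{lemma}\label{lC}
For any $z^0\in\OO$ system \eqref{gen} has a unique local solution with
$z(0)=z^0$. It depends continuously on $z^0$ in $h^-$, and the time of existence
is bounded from below in terms of $\dist(z^0,\p\OO)$. If $z^0\in h^+$, then the
solution is continuous in $h^+$ and $|z(t)|_+\le|z^0|_++C|t|$. If
$\varpi'=\varpi$, then two such solutions satisfy, for $t\ge0$,
\begin{equation}\label{stab}
|z(t)-z'(t)|_+\le e^{Ct}\Big(|z(0)-z'(0)|_++\int_0^t|(Y-Y')(s,z(s))|_+\,ds\Big),
\end{equation}
where $C$ depends on $\sup|z(s)|_+$ and on the Lipschitz constant of $Y'$.
\end{lemma}

\begin{proof}
Since $\varpi$ depends only on the actions, the Cauchy problem is equivalent to
the relations
\begin{equation}\label{duh}
z=e^{i\vartheta}(z^0+\zeta),\quad
\vartheta(t)=\int_0^t\varpi(z^0+\zeta)\,ds,\quad
\zeta(t)=\int_0^te^{-i\vartheta}\,Y(s,z)\,ds .
\end{equation}
We regard them as a fixed point problem for $\zeta$ in a small ball of
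$C([-T,T];h^+)$. By \eqref{freq2}, two curves $\zeta,\zeta'$ give phases with
$|\vartheta_n-\vartheta_n'|\le CT\sup|\zeta-\zeta'|_+$ for all $n$. So for small
$T$ we get a contraction. If $\zeta$ is fixed and $z^0$ varies in $h^-$, then each
$\vartheta_n$ varies continuously. Hence the unitary operators $e^{i\vartheta}$
vary continuously in the strong topology, uniformly in $t$. Therefore the
contraction, and with it the fixed point, depends continuously on $z^0$. The
assertions on solutions in $h^+$ follow from \eqref{duh}, and from \eqref{diff},
\eqref{freq2} and the Gronwall lemma.
\end{proof}

Existence and uniqueness remain true, with the same proof, if \eqref{gen} is
coupled to finitely many ordinary differential equations and the coupling is
Lipschitz.

\begin{proof}[Proof of Theorem~\ref{tW}]
By Lemmas~\ref{lB} and~\ref{lC}, to get a global continuous flow it suffices to
show that on a bounded time interval $|t|<T$ any solution is precompact. For
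$\varkappa\ge1$ set
$$
Q(u)=(\varkappa^2-\p_x^2)^{-1/2}\,u\,(\varkappa^2-\p_x^2)^{-1/2},\qquad
[u]^2=\sum_n\frac{|\hat u_n|^2}{n^2+\varkappa^2}.
$$
The Hilbert--Schmidt norm $\|Q(u)\|$ is equivalent to $\varkappa^{-1/2}[u]$,
uniformly in $\varkappa$. For $u\in H_0^0$ Hill's formula gives
${\det}_2(1+Q(u))=(\Delta(-\varkappa^2)-2)/(2\cosh2\pi\varkappa-2)$, where $\Delta$
is the discriminant. So this determinant depends only on the actions, and by
continuity the same is true on $H_0^{-1}$. If $\|Q(u)\|\le\frac12$, then
$\alpha=-\log\det_2(1+Q)$ satisfies
$$
\tfrac13\|Q(u)\|^2\le\alpha(u)\le\|Q(u)\|^2,\qquad
|d\alpha(u)F|\le2\|Q(u)\|\,\|Q(F)\| .
$$
Let $u(t)=\Psi^{-1}(z(t))$. By \eqref{duh},
$\alpha(u(t))=\alpha(\Psi^{-1}(z^0+\zeta(t)))$. Using the invariance of $\alpha$
once more and \eqref{A}, we find that
$\frac d{dt}\alpha(u)=d\alpha(u)\Pi f(\p_x^{-1}u)$. But
$$
[\Pi f(\p_x^{-1}u)]\le\varkappa^{-1}\Lip(f)\,\|u\|_{-1}\le2\Lip(f)\,[u] .
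$$
So $|\dot\alpha|\le C\alpha$, with $C$ independent of $\varkappa$. A continuity
argument now shows that $[u(t)]\le C_T[u(0)]$ for $|t|<T$ and all large
$\varkappa$. As $[u(0)]\to0$ when $\varkappa\to\infty$, the curve is bounded in
$H_0^{-1}$ and has uniformly small Fourier tails. So it is precompact.

Let $z(0)\in h^+$ and denote $Y=A(z)f(\phi(z))$. By \eqref{A},
$\frac d{dt}|z|_+^2=2\int uf(\p_x^{-1}u)\,dx=0$. From \eqref{duh} and
\eqref{freq2} we have $z(t+s)=e^{is\om(z(t))}z(t)+sY+o(s)$ in $h^+$. That is, up to
$o(s)$ in $H_0^0$, the function $u(t+s)$ is the KdV evolution of $u(t)$ plus
$s\Pi f(\p_x^{-1}u(t))$. KdV trajectories in $H_0^0$ are limits of smooth ones, so
they satisfy KdV in $H_0^{-3}$. Hence $u$ satisfies \eqref{eq} in $H_0^{-3}$.

Finally, let $f$ and $u(0)$ be smooth. If $u(t)$ is continuous in $H_0^m$, then
$\Pi f(\p_x^{-1}u)$ is continuous in $H_0^{m+1}$. By \eqref{A} and
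Theorem~\ref{tK}~iv), $Y$ is continuous in $h^{m+3/2}$. So by \eqref{duh}, $u(t)$
is continuous in $H_0^{m+1}$, and we conclude by induction.
\end{proof}

From now on $K$ is the ball $\BB=\{|z|_+\le R\}$, and $\delta$ and
$\OO=\OO_\delta(\BB)$ correspond to it.

\begin{lemma}\label{lR}
Let $\varpi$ be a frequency map and $\bar f$ a smooth Lipschitz function. Then the
system $\dot z=i\varpi(z)z+A(z)\bar f(\phi(z))$ defines a continuous flow
${\cal S}^t$ in the open ball $\{|z|_+<R\}$ of $h^+$. This flow preserves $|z|_+$
and a finite measure which is positive on non-empty open sets.
\end{lemma}

\begin{proof}
The norm is conserved by \eqref{A}, so Lemma~\ref{lC} gives the flow. We construct
a Gibbs measure by truncation, as in \cite{B}. Let $\bar V'=-\bar f$ and
$$
{\cal H}(z)=\int_0^1\sum_n\big(\varpi_n(\sqrt\tau z)-n^3\big)|z_n|^2\,d\tau
+\int\bar V(\phi(z))\,dx .
$$
This function is bounded on $\BB$ and continuous in the norm of $h^+$. Let
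$\mathbf P$ be the Gaussian measure under which the $z_n$ are independent, with
densities proportional to $e^{-n^3|z_n|^2}$. It is carried by $h^+$ and has full
support. Put ${\mathsf w}(z)=(R^2-|z|_+^2)e^{-{\cal H}(z)}$ on $\BB$ and
${\mathsf w}=0$ outside.

Let $\pi_M$ be the projection to $\C^M$, and replace the last term of the system
by its projection. On $\C^M$ we get a Hamiltonian system with the hamiltonian
$\sum n^3I_n+{\cal H}$, which still conserves $|z|_+$. By the Liouville theorem its
flow ${\cal S}^t_M$ satisfies
$$
\int\varphi({\cal S}_M^t\pi_Mz)\,{\mathsf w}(\pi_Mz)\,d\mathbf P=
\int\varphi(\pi_Mz)\,{\mathsf w}(\pi_Mz)\,d\mathbf P
$$
for any bounded continuous $\varphi$. By \eqref{stab},
${\cal S}_M^t\pi_Mz\to{\cal S}^tz$ in $h^+$. Passing to the limit we see that the
measure ${\mathsf w}\,d\mathbf P$ is invariant.
\end{proof}

\section{High modes as rotators}\label{s4}

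Let $L$ be fixed, let $N$ tend to infinity along a sequence, and let
$k_1,\dots,k_L$ be positive integers, depending on $N$, such that
\begin{equation}\label{sep}
C^{-1}N\le k_j\le CN,\qquad |k_j-k_{j'}|\to\infty\quad\text{for }j\ne j'.
\end{equation}
For $a\in\C^L$ denote
$$
Ea=\sum_j\sqrt{k_j}\,a_j1_{k_j},\qquad W_a(x)=2\Im\sum_ja_je^{ik_jx}.
$$
Then $|Ea|_-=\|W_a\|_0=\sqrt2|a|$ and $d\phi(0)Ea=W_a$. The next theorem says that
well separated high modes decouple from each other and from the low ones. In
$H_0^{-1}$ it plays the role of the smoothing property iv).

\begin{theorem}\label{tD}
As $N\to\infty$, the following holds.

i) $\phi(z+Ea)-\phi(z)-W_a\to0$ in $L_2$, uniformly on compact subsets of
$\OO\times\{|a|<\delta/2\}$. The same is true for the first derivatives with
respect to each fixed variable $z_n,\bar z_n,a_j,\bar a_j$.

ii) The functions $N^{-1}\big(\om^*_{k_j}(E\sqrt J\,)+6k_jJ_j\big)$ and their first
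derivatives tend to zero, locally uniformly in the domain
$\{J\in(0,\infty)^L:\ \sum J_j<\delta^2/4\}$.
\end{theorem}

The theorem is proved in Section~\ref{s6}. Let us fix amplitudes $r_j>0$ with
$|r|<\delta/2$. By Lemma~\ref{lB} and the Montel theorem, along a subsequence
\begin{equation}\label{lim}
\om_n(z+Er)\to\varpi_n(z)\qquad\forall\,n,\quad\forall\,z\in\OO .
\end{equation}
The functions $\varpi_n$ are holomorphic in the complex $2\delta$-neighbourhood of
$\BB$, and on each $\C^M$ the convergence holds with all derivatives. The bounds of
Lemma~\ref{lB} pass to the limit, first for sequences with finite support and then
by continuity. So $\varpi$ is a frequency map, with constants which depend only on
$R$.

Next assume that the modes are in resonance in the following sense. There are
$M_j\in\Z^D$ and $l_j\in\Z$, independent of $N$, and vectors $\kappa\in\Z^D$,
$\Omega\in\R^D$, depending on $N$, such that
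\begin{equation}\label{res}
k_j=M_j\cdot\kappa+l_j,\qquad k_j^3-6r_j^2k_j=M_j\cdot\Omega+o(N).
\end{equation}
For $\sigma\in\T^D$ and $\psi\in\R^L$ set
$w(x,\sigma,\psi)=2\sum_jr_j\sin(M_j\cdot\sigma+l_jx+\psi_j)$, and consider the
system
\begin{equation}\label{rot}
\begin{aligned}
\dot z&=i\varpi(z)z+A(z)\int f(\phi(z)+w)\,d\sigma,\\
\ddot\psi_j&=-6\iint f(\phi(z)+w)\,\frac{\p w}{\p\psi_j}\,d\sigma\,dx .
\end{aligned}
\end{equation}

\begin{lemma}\label{lA}
Let $(z,\psi)$ be a solution of \eqref{rot} on $[0,T]$ such that $z(t)\in\OO$ and
$z(0)$ has finite support, with arbitrary $\psi(0)$ and $\dot\psi(0)$. Then there
are finite-gap functions $u^N$ such that
$$
\limsup_{N\to\infty}\ \sup_{0\le t\le T}\|S^tu^N-\Psi^{-1}(z(t))\|_{-1}\le\sqrt2\,|r| .
$$
\end{lemma}

\begin{proof}
We may assume that
\begin{equation}\label{fast}
|m\cdot\Omega|\to\infty\qquad\forall\,m\in\Z^D\setminus\{0\}.
\end{equation}
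Indeed, \eqref{res} survives if we add to $\Omega$ a vector $\sqrt N\xi$ with
$\xi\in[0,1]^D$. For each $m\ne0$ the set of $\xi$ with
$|m\cdot(\Omega+\sqrt N\xi)|<N^{1/4}$ has measure at most $2N^{-1/4}$. So for large
$N$ some $\xi$ avoids these sets for all $|m|\le N^{1/(8D)}$.

{\it Initial data.} By Theorem~\ref{tD}~ii) and \eqref{res}, the equations
$\om_{k_j}(E\sqrt J\,)=M_j\cdot\Omega+\dot\psi_j(0)$ have the form
$J_j=r_j^2+o(1)$, where the last term is $C^1$-small near the point $(r_j^2)$.
So they have a solution $J^N\to(r_j^2)$. We put
$a_j(0)=(J_j^N)^{1/2}e^{i\psi_j(0)}$ and $u^N=\Psi^{-1}(z(0)+Ea(0))$.

{\it Estimates.} Let us write $\Psi(S^tu^N)=y(t)+Ea(t)$, where $y_{k_j}=0$ for all
$j$, and
$$
a_j=|a_j|\exp i\big(M_j\cdot\Omega\,t+\psi_j^N\big),\qquad
{\cal I}_j(t)=I_{k_j}(t)-I_{k_j}(0).
$$
Fix a small $\e_0>0$. Let $T_N\le T$ be the largest time up to which
$|y-z|_-\le\e_0$ and $\big||a_j|-r_j\big|\le\e_0$ for all $j$. On $[0,T_N]$ the last
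term $Y$ of \eqref{eqz} is bounded in $h^+$. Hence $|y|_+\le C$, so $y$ stays in a
fixed compact subset of $\OO$, and each $\dot y_n$ is bounded uniformly in $N$.
Since $|Y_{k_j}|\le CN^{-1/2}$ and $I_{k_j}=k_j|a_j|^2$, we also have
$$
\dot{\cal I}_j=O(1),\qquad |a_j(t)|-|a_j(0)|=O(N^{-1}),\qquad
\frac d{dt}\arg a_j=\om_{k_j}(y+Ea)+O(N^{-1}).
$$
By \eqref{freq}, $|\om_{k_j}(y+Ea)-\om_{k_j}(Ea)|\le C|y|_+^2/k_j$. By
Theorem~\ref{tD}~ii),
$\om_{k_j}(Ea(t))=\om_{k_j}(Ea(0))-6{\cal I}_j+o(1)$. Therefore
\begin{equation}\label{a1}
\dot\psi_j^N=\dot\psi_j(0)-6{\cal I}_j+o(1).
\end{equation}
The derivative $\dot{\cal I}_j$ is the integral of $f(\phi)$ times the derivative
of $\phi=\phi(y+Ea)$ with respect to $\arg a_j$. So Theorem~\ref{tD}~i) and
\eqref{lim} give, for each fixed $n$,
\begin{equation}\label{a2}
\begin{aligned}
\dot{\cal I}_j&=\int f(\phi(y)+w)\,\frac{\p w}{\p\psi_j}\,dx+o(1),\\
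\dot y_n&=i\varpi_n(y)y_n+\big(A(y)f(\phi(y)+w)\big)_n+o(1),
\end{aligned}
\end{equation}
where $w$ is evaluated at $(x,\kappa x+\Omega t,\psi^N)$.

{\it The limit.} By the Arzel\`a--Ascoli theorem, from any subsequence we can extract
another one along which $T_N$ converges and $(y,\psi^N,{\cal I})$ converges
uniformly, the first component in $h^-$. If
${\cal F}\in L_1([0,T]\times\T;C(\T^D))$, then
$$
\int_0^t\!\!\int{\cal F}(s,x,\kappa x+\Omega s)\,dx\,ds\to
\int_0^t\!\!\iint{\cal F}(s,x,\sigma)\,d\sigma\,dx\,ds .
$$
For trigonometric polynomials in $\sigma$ this follows from \eqref{fast} and the
Riemann--Lebesgue lemma, and in general by density. Integrating \eqref{a1} and
\eqref{a2} in time, we see that the limit solves \eqref{rot} with the same initial
data as $(z,\psi)$. By uniqueness it equals $(z,\psi)$. Hence $T_N=T$ for large $N$,
and $y\to z$ uniformly. It remains to note that $\phi(y+Ea)=\phi(z)+W_a+o(1)$ and
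$\|W_a\|_0\to\sqrt2|r|$.
\end{proof}

\section{Proof of the main theorem}\label{s5}

We treat one pair $(v,v')$ and indicate in Step~4 what changes for several pairs.
We may assume that $\eta<\delta/4$ and, truncating the Fourier series, that
$\hh=v'-v$ is a trigonometric polynomial with $\|v\|_0+\|\hh\|_0+6\eta<R$. It
suffices to prove \eqref{main} with $\eta$ replaced by $C_R\eta$, where $C_R$
stands for constants which depend only on $R$.

We use two groups of high modes. The {\it cloud} consists of $L\gg1$ modes of
amplitude $\eta L^{-1/2}$. The {\it packets} consist of a fixed number $P$ of modes
of amplitude $\rho$. In Steps 1--3 we define a control system, in Step~4 we steer it
from $v$ to $v'$, and in Steps 5--6 we store the control in the initial state of the
cloud.
\medskip

\noindent{\bf Step 1. The cloud.} For
$\sigma=(\sigma_0,\sigma_1,\sigma_2)\in\T^3$ put
$$
\chi_j(\sigma)=e^{i(\sigma_0+j\sigma_1+j^2\sigma_2)},\qquad
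\Theta_L=L^{-1/2}\sum_{j=1}^L\chi_j .
$$
Then $\int|\Theta_L|^2=1$. Also $\int|\Theta_L|^4\le2$, since a pair of integers is
determined up to order by its sum and its sum of squares. We restrict $L$ to a
sequence along which $2\Im\Theta_L$ converges in law. The limit $\Xi$ is symmetric
and has a finite fourth moment. Let $\Gamma$ be an independent centred Gaussian
variable of variance $2$. For $0<b<1$ denote by $\mu_b$ the law of
$\eta(b\,\Xi+\sqrt{1-b^2}\,\Gamma)$, and set $f_b=f*\mu_b$.

The convolution of a Lipschitz function with a Gaussian is entire, and its
derivatives of positive order are bounded in horizontal strips. So $\p_bf_b$ and
$\p_b^2f_b$ are real-analytic on $\R$ and bounded together with each of their
derivatives, locally uniformly in $b$. The next lemma is the only place where we
use that $f$ is not affine.

\begin{lemma}\label{lG}
There is $b_0\in(0,1)$ such that $g=\p_bf_b|_{b=b_0}$ is not a polynomial.
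\end{lemma}

\begin{proof}
First we check that $\Xi$ is not Gaussian (cf.\ \cite{JH,Ma,CM}). Regard $\Theta_L$
as an element of $L_2(d\sigma_1)$. For $\sigma_2=0$ we have
$|\Theta_L|^2\le\pi^2/(L\sigma_1^2)$, so its norm outside the interval
$|\sigma_1|\le16\pi/L$ is at most $\frac14$. Hence for $|\sigma_2|\le(2L)^{-2}$ it is
at distance at most $\frac12$ from a function supported in this interval. Adding
$2\pi a/q$ to $\sigma_2$ applies a unitary Fourier multiplier which is $q$-periodic
in $j$, and so is a linear combination of $q$ translations. Thus, if $q\le\e L$ and
$|\sigma_2-2\pi a/q|\le(2L)^{-2}$, then a set of measure at most $16\e$ carries at
least $\frac34$ of the integral $\int|\Theta_L|^2d\sigma_1$. So the set
${\cal E}=\{|\Theta_L|^2\ge(64\e)^{-1}\}$ carries at least $\frac12$ of it. For
different reduced fractions $a/q$ these intervals of $\sigma_2$ are disjoint, and for
large $L$ their total measure is at least $c\e^2$. Therefore
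$$
\tfrac12c\e^2\le\int_{\cal E}|\Theta_L|^2\,d\sigma\le(2|{\cal E}|)^{1/2}.
$$
For fixed $\sigma_1,\sigma_2$ the argument of $\Theta_L$ is uniformly distributed.
So ${\mathbb P}(|\Xi|\ge t)\ge c't^{-8}$ for large $t$, and $\Xi$ is not Gaussian.

The function $f'\in L_\infty$ is not constant, so the support of its Fourier
transform contains a point $\xi_0\ne0$. We have
$$
\hat\mu_b(\xi)=e^{-\eta^2\xi^2}{\mathsf c}(\eta b\xi),\qquad
{\mathsf c}(\tau)=e^{\tau^2}\,\EE e^{i\tau\Xi}.
$$
If the even function ${\mathsf c}$ were constant near zero, then $\Xi$ would have
the moments of $\Gamma$ and so would be Gaussian. Hence $\p_b\hat\mu_b(\xi_0)\ne0$
at some $b=b_0$. Now $g'=f'*\p_b\mu_b|_{b=b_0}$, where the second factor is in
$L_1(\R)$. If $g'$ were zero, then by Wiener's theorem \cite[Theorem~9.3]{R} the
Fourier transform of that factor would vanish at $\xi_0$. So $g$ is not constant.
Being bounded, it is not a polynomial.
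\end{proof}

\noindent{\bf Step 2. The packets.} They will make the control depend on $x$.

\begin{lemma}\label{lP}
For any integers $l\ge0$ and $d\ge225$ there are finitely many integers $m_j\ne0$
with $\sum|m_j|=d$, and integer linear functions $p_j=c_jN+c_j'$ with distinct and
arbitrarily large slopes $c_j$, such that for all $N$
\begin{equation}\label{pack}
\sum m_jp_j=l,\qquad\sum m_jp_j^3=l^3 .
\end{equation}
\end{lemma}

\begin{proof}
The fourth difference of a cubic polynomial vanishes. So the block
$m=(4,-6,4,-1)$, $p_j=jcN+l$ $(1\le j\le4)$ satisfies \eqref{pack} and has
$\sum|m_j|=15$. The block $m=(1,-4,6,-4,1)$, $p_j=jcN$ $(1\le j\le5)$ satisfies
\eqref{pack} with $l=0$ and has $\sum|m_j|=16$. Any integer $d-15\ge210$ is a sum of
numbers equal to $15$ or $16$. So we can join to the first block suitably many
blocks of the two kinds with $l=0$, taking for $c$ different large powers of $7$.
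\end{proof}

Given $\Lambda$ and a finite set ${\cal D}$ of integers $d\ge225$, we take one such
packet for each $\iota=(l,d)$ with $0\le l\le\Lambda$ and $d\in{\cal D}$, all slopes
being different. Let $p=(p_1,\dots,p_P)$ list all their wave numbers. The packets
define vectors $m^\iota\in\Z^P$ with disjoint supports. For a small complex vector
$\beta=(\beta_\iota)$ and for $\alpha\in\T^P$ set
\begin{equation}\label{b}
b=b_0+\Re\sum_\iota\beta_\iota e^{i(lx-m^\iota\cdot\alpha)},\qquad
{\mathsf s}(\alpha)=2\rho\sum_{j=1}^P\sin\alpha_j,
\end{equation}
and define
$$
F(x,s;\beta)=\int_{\T^P}f_b\big(s+{\mathsf s}(\alpha)\big)\,d\alpha .
$$
This function is Lipschitz in $s$ with the constant $\Lip(f)$. Uniformly in $x$ and
$s$ we have
\begin{equation}\label{F}
F=\bar f(s)+F'(x,s)\beta+O(|\beta|^2),\qquad
F'(x,s)\beta=\Re\sum_\iota\beta_\iota e^{ilx}g_\iota(s),
\end{equation}
where $\bar f$ is smooth and Lipschitz, and
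$g_\iota(s)=\int g(s+{\mathsf s}(\alpha))e^{-im^\iota\cdot\alpha}d\alpha$. Let us
expand $g$ by the Taylor formula. The harmonic $e^{im^\iota\cdot\alpha}$ first appears
in ${\mathsf s}^d$, and there its coefficient is not zero. So, uniformly in $s$,
\begin{equation}\label{gi}
g_\iota=c_\iota\rho^d\big(g^{(d)}+O(\rho)\big),\qquad c_\iota\ne0 .
\end{equation}

\begin{lemma}\label{lF}
One can choose ${\cal D}$, $\Lambda$, $\rho\le\eta P^{-1/2}$ and $C_1$ in such a way
that for each $z\in\BB$ there is a vector $\beta[z]$ satisfying
$$
|\beta[z]|\le C_1,\qquad\big\|F'(\cdot,\phi(z))\beta[z]-\hh\big\|_{L_2}\le\eta .
$$
\end{lemma}

\begin{proof}
The functions $\phi=\phi(z)$, $z\in\BB$, are bounded in $H^1$, and $|\phi|\le2R$. Since
$g$ is analytic and is not a polynomial, the functions $g^{(d)}$, $d\ge225$, have no
common zero. Choose a finite set ${\cal D}$ such that
$\sum_{d\in\cal D}(g^{(d)})^2>0$ on $[-2R,2R]$. Then
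$$
\hh=\sum_{d\in\cal D}\hh_d\,g^{(d)}(\phi),\qquad
\hh_d=\frac{\hh\,g^{(d)}(\phi)}{\sum_{d'\in\cal D}g^{(d')}(\phi)^2},
$$
and the functions $\hh_d$ are bounded in $H^1$, uniformly in $z$. Write the partial
Fourier sum of $\hh_d$ as $\Re\sum_{l=0}^\Lambda\hh_{d,l}e^{ilx}$ and put
$\beta_\iota[z]=\hh_{d,l}/(c_\iota\rho^d)$. By \eqref{gi} the error is at most
$C\Lambda^{-1}+C_\Lambda\rho$. It remains to choose first $\Lambda$ and then $\rho$.
\end{proof}

\noindent{\bf Step 3. The control system.} Let $N=q^4$, where $q\to\infty$ is an
integer, and let $k_0=c_0N$ with an integer $c_0$ bigger than all the slopes. The
wave numbers of the cloud are
$$
k_j=k_0+jq,\qquad1\le j\le L .
$$
Together with $p_1,\dots,p_P$ they satisfy \eqref{sep}, and the vector $r$ of all
$L+P$ amplitudes has $|r|\le\sqrt2\eta<\delta/2$. For each $L$ we fix a subsequence of
$N$ along which \eqref{lim} holds, and denote the limit by $\varpi^L$. Using the Montel
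theorem again, we pass to a subsequence of $L$ along which $\varpi^L_n(z)\to\varpi_n(z)$
for all $n$ and $z\in\OO$, where $\varpi$ is a frequency map. These limits depend only
on the wave numbers and the amplitudes, so the choices made below do not affect them.
The control system is
\begin{equation}\label{con}
\dot z=i\varpi(z)z+A(z)F\big(\cdot,\phi(z);\beta(t)\big).
\end{equation}
For $\beta=0$ it defines the flow ${\cal S}^t$ of Lemma~\ref{lR}.
\medskip

\noindent{\bf Step 4. Steering by small controls.}

\begin{lemma}\label{lS}
There is $C_2$ with the following property. For each large integer $\nn$ one can find
$T\ge\nn$, a control $\beta\in C_0^\infty(0,T)$ with
\begin{equation}\label{small}
\|\beta\|_{L_1}\le C_2,\qquad\|\beta\|_{H^1}\le C_2\nn^{-1/2},
\end{equation}
and a solution $z(t)\in\BB$ of \eqref{con}, such that $z(0)$ has finite support and
$$
\|\Psi^{-1}(z(0))-v\|_{-1}\le\eta,\qquad\|\Psi^{-1}(z(T))-v'\|_{-1}\le C_R\eta .
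$$
\end{lemma}

\begin{proof}
{\it One pulse.} Let $\tau<1$ and let $\gamma_\tau\in C_0^\infty(0,\tau)$ be a
non-negative function with integral $1$. Take $z$ with $|z|_+\le R-\eta$. On $[0,\tau]$
we compare $y(t)={\cal S}^{t-\tau}z$ with the solution $y'(t)$ of \eqref{con} which has
the same initial value and the control $\nn^{-1}\gamma_\tau(t)\beta[z]$. Denote
$z^\sharp=y'(\tau)$. By \eqref{stab} the curve $\zeta=\nn(y'-y)$ is bounded in $h^+$ by a
constant independent of $z$, $\tau$ and large $\nn$. So by \eqref{freq2} and \eqref{F},
$$
\dot\zeta=i\varpi(y)\zeta+\gamma_\tau X(y)+O(1+\nn^{-1}\gamma_\tau^2),\qquad
X(y)=A(y)F'(\cdot,\phi(y))\beta[z],
$$
where the error is measured in $h^+$. Since $\BB$ is compact in $h^-$, the vectors
$X(y)$ lie in a fixed compact subset of $h^+$. On this set the operators
$\exp(i\int_t^\tau\varpi(y)\,ds)$ converge uniformly to the identity as $\tau\to0$. Also
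$|y(t)-z|_-\to0$ uniformly, since $y(t)\in\BB$ and each $\dot y_n$ is bounded. By the
Duhamel formula we can therefore fix $\tau$ such that, for all large $\nn$ and all $z$,
$$
z^\sharp=z+\nn^{-1}\big(X(z)+\xi\big),\qquad|\xi|_+\le\eta .
$$
Put ${\cal N}(z)=(\eta^2+|z|_+^2)^{1/2}$. The two identities \eqref{A} and
Lemmas~\ref{lB} and~\ref{lF} now give
\begin{equation}\label{kick}
\begin{gathered}
\big\|\Psi^{-1}(z^\sharp)-\Psi^{-1}(z)-\nn^{-1}\hh\big\|_{-1}\le C_R\eta\,\nn^{-1}+O(\nn^{-2}),\\
{\cal N}(z^\sharp)\le{\cal N}(z)+(\|\hh\|_0+2\eta)\,\nn^{-1}+O(\nn^{-2}).
\end{gathered}
\end{equation}

{\it Iteration.} We construct open sets $U_0,\dots,U_\nn$ in $h^+$, each of diameter at
most $\nn^{-2}$. Let $U_0$ be a neighbourhood of $\Psi(v)$. Given $U_j$, Lemma~\ref{lR}
and the Poincar\'e recurrence theorem provide a time $t_j>1$ and a point
$z^j\in U_j\cap{\cal S}^{t_j}U_j$. On the next time interval, of length $t_j$, we set
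$\beta=0$ during the time $t_j-\tau$ and then apply the pulse which corresponds to $z^j$.
The resulting evolution is a local homeomorphism of $h^+$. It sends the point
${\cal S}^{-t_j}z^j\in U_j$ to $(z^j)^\sharp$. For $U_{j+1}$ we take a small
neighbourhood of $(z^j)^\sharp$ which lies in the image of $U_j$.

By the second estimate \eqref{kick}, on all these sets
$|z|_+\le\|v\|_0+\|\hh\|_0+4\eta<R-\eta$. So the construction can be continued, and the
trajectories stay in $\BB$. The points of $U_0$ whose trajectories pass through all the
$U_j$ form a non-empty open set, and we choose in it $z(0)$ with finite support. Summing
the first estimates \eqref{kick} we get the assertion on $z(T)$, where $T=\sum t_j$. The
control consists of $\nn$ disjoint pulses of a fixed shape and of height $O(\nn^{-1})$,
which gives \eqref{small}.
\end{proof}

If there are several pairs $(v,v')$, we make the choices in Lemma~\ref{lF} and the
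choice of $\tau$ for all of them at once, and apply the recurrence theorem to the product
of the invariant measures. Then the times $t_j$, and so $T$, are the same for all pairs.
The two remaining steps do not change $T$ and are made for each pair separately.
\medskip

\noindent{\bf Step 5. Storing the control.} The low modes will disturb the phases of the
packets, and we compensate for this in advance. With $b$ as in \eqref{b} put
$$
G_j(z,\beta)=-6\iint f_b\big(\phi(z)+{\mathsf s}(\alpha)\big)
\frac{\p{\mathsf s}}{\p\alpha_j}\,d\alpha\,dx,\qquad1\le j\le P .
$$
For $\beta=0$ the integrand is a derivative in $\alpha_j$. So $|G(z,\beta)|\le C|\beta|$.
Let $z(t),\beta(t)$ be as in Lemma~\ref{lS}. Define $\psi(t)\in\R^P$ by the relations
$\ddot\psi=G(z,\beta)$, $\psi(0)=\dot\psi(0)=0$, and put
$\tilde\beta_\iota=\beta_\iota e^{-im^\iota\cdot\psi}$. Then $(z,\psi)$ solves the system
\begin{equation}\label{closed}
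\dot z=i\varpi(z)z+A(z)F(\cdot,\phi(z);\beta),\quad\ddot\psi=G(z,\beta),\quad
\beta_\iota=\tilde\beta_\iota(t)e^{im^\iota\cdot\psi},
\end{equation}
in which we now regard $\tilde\beta(t)$ as given. By \eqref{small}, $|\dot\psi|\le C$
uniformly in $\nn$. Hence $\|\tilde\beta\|_{H^1(\R)}\le C\nn^{-1/2}$, and the $L_1$-norm of
the Fourier transform of $\tilde\beta$ admits the same bound. So the real function
$$
b(t,\vartheta)=b_0+\Re\sum_\iota\tilde\beta_\iota(t)e^{-i\vartheta_\iota},
\qquad\vartheta_\iota\in\T,
$$
equals $\int e^{i(\nu t+{\mathsf e}\cdot\vartheta)}\,{\mathfrak m}(d\nu,d{\mathsf e})$. Here
$\nu\in\R$, ${\mathsf e}=({\mathsf e}_\iota)$ is an integer vector, and $\mathfrak m$ is a
complex measure with $\|{\mathfrak m}\|\le b_0+C\nn^{-1/2}$. We fix $\nn$ so large that
$\|{\mathfrak m}\|<1$ and $b\ge b_0/2$. From now on $T$ is fixed.

Define a random triple $(\theta,\nu,{\mathsf e})$ as follows. With probability
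$\|{\mathfrak m}\|$ draw $(\nu,{\mathsf e})$ from the law $|{\mathfrak m}|/\|{\mathfrak m}\|$,
and let $e^{i\theta}$ be the value of $d{\mathfrak m}/d|{\mathfrak m}|$ at this point.
Otherwise let $\nu=0$, ${\mathsf e}=0$, and let $\theta$ be uniform on $\T$. Then
$$
\EE\,e^{i(\theta+\nu t+{\mathsf e}\cdot\vartheta)}=b(t,\vartheta)\qquad\forall\,t,\vartheta .
$$
Take independent copies $(\theta_j,\nu_j,{\mathsf e}_j)$ of the triple and set
$$
w_L(\sigma;t,\vartheta)=2\eta L^{-1/2}\Im\sum_{j=1}^LX_j\chi_j(\sigma),\qquad
X_j=e^{i(\theta_j+\nu_jt+{\mathsf e}_j\cdot\vartheta)} .
$$
Let $\mu^L_{t,\vartheta}$ be the distribution of $w_L$ as a function of $\sigma\in\T^3$, and
let ${\cal W}$ be the Kantorovich distance between measures on $\R$.

\begin{lemma}\label{lW}
For each $L$ one can choose values of the triples in such a way that the functions
$\e_L(t)=\int{\cal W}(\mu^L_{t,\vartheta},\mu_{b(t,\vartheta)})\,d\vartheta$ tend to zero in
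$L_1(0,T)$.
\end{lemma}

\begin{proof}
Fix $t$, $\vartheta$ and $\xi\in\R$, and consider the random variable
$Z=\int e^{i\xi w_L}d\sigma$. For a fixed $\sigma$ we have
$w_L=2\eta b\Im\Theta_L+\sum\zeta_j$, where the variables
$\zeta_j=2\eta L^{-1/2}\Im((X_j-b)\chi_j)$ are independent, centred and $O(L^{-1/2})$.
Their total variance is
$$
2\eta^2(1-b^2)-2\eta^2\Re\Big(\EE(X_1-b)^2\,L^{-1}\sum_j\chi_j^2\Big),
$$
and the second term tends to zero in $L_2(d\sigma)$. Hence
$\EE e^{i\xi\sum\zeta_j}\to e^{-\eta^2(1-b^2)\xi^2}$ in $L_1(d\sigma)$, and so
$\EE Z\to\hat\mu_b(\xi)$.

If we replace one $X_j$ by an independent copy, then $Z$ changes by at most
$CL^{-1/2}(|c_j^+|+|c_j^-|)+CL^{-1}$, where $c_j^\pm=\int e^{i\xi w_L}\chi_j^{\pm1}d\sigma$.
By the Bessel inequality $\sum_{j,\pm}|c_j^\pm|^2\le1$. So the Efron--Stein inequality shows
that the variance of $Z$ is $O(L^{-1})$.

Thus the characteristic function of $\mu^L_{t,\vartheta}$ converges at each point, in
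probability, to that of $\mu_b$. The second moment of $\mu^L_{t,\vartheta}$ equals $2\eta^2$.
Hence ${\cal W}(\mu^L_{t,\vartheta},\mu_b)$ is bounded and tends to zero in probability. By
dominated convergence $\EE\int_0^T\e_L\,dt\to0$, and the lemma follows.
\end{proof}

\noindent{\bf Step 6. End of the proof.} We apply the construction of Section~\ref{s4} to
the $L+P$ modes of Step~3, with the torus $\T^D=\T^3\times\T^P=\{(\sigma,\alpha)\}$. The
linear phases which enter the function $w$ are $\alpha_j$ for the mode $p_j$, and
$$
\sigma_0+j\sigma_1+j^2\sigma_2+{\mathsf e}_j\cdot\vartheta,\qquad
\vartheta_\iota=m^\iota\cdot\alpha-lx,
$$
for the mode $k_j$. Denote $r_0=\eta L^{-1/2}$ and take
$$
\kappa=(k_0,\,q,\,0,\,p),\quad
\Omega=\big(k_0^3-6r_0^2k_0,\ 3k_0^2q-6r_0^2q,\ 3k_0q^2,\ (p_j^3-6\rho^2p_j)_{j\le P}\big).
$$
By \eqref{pack} the first relation \eqref{res} holds. The second one is exact for the
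packets. For the cloud it holds with the error
$j^3q^3-\sum_\iota{\mathsf e}_{j\iota}(l^3-6\rho^2l)$, which is $O(N^{3/4})$ for a fixed $L$.

Let us solve the corresponding system \eqref{rot}, with the frequency map $\varpi^L$. We
denote the solution by $(z^L,\psi^L,\varphi^L)$, where $\psi^L$ are the phases of the packets
and $\varphi^L$ those of the cloud. The initial data are
$$
z^L(0)=z(0),\qquad\psi^L(0)=\dot\psi^L(0)=0,\qquad
\varphi_j^L(0)=\theta_j,\qquad\dot\varphi_j^L(0)=\nu_j .
$$
The following estimates hold for $t\le T$ while $z^L\in\OO$, with constants independent of
$L$. The function $f(\phi(z^L)+w)$ is bounded in $L_2(d\sigma\,d\alpha\,dx)$. So
$|z^L|_+\le C$ and $|\ddot\varphi_j^L|\le CL^{-1/2}$, whence
$\varphi_j^L=\theta_j+\nu_jt+O(L^{-1/2})$. Since the $\chi_j$ are orthonormal, we get
$$
w={\mathsf s}(\alpha+\psi^L)+w_L(\sigma;t,\vartheta)+O(L^{-1/2})\quad\text{in }L_2(d\sigma),
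$$
uniformly in $\alpha$ and $x$. In the equations for $z^L$ and $\psi^L$ we integrate first
over $\sigma$. This replaces $f(\phi+w)$ by
$f_{b(t,\vartheta)}(\phi+{\mathsf s}(\alpha+\psi^L))$, with an error at most
$C{\cal W}(\mu^L_{t,\vartheta},\mu_{b(t,\vartheta)})+CL^{-1/2}$. For a fixed $x$ the vector
$\vartheta$ is uniformly distributed as a function of $\alpha$. So after the integration over
$\alpha$ the error is at most $C\e_L(t)+CL^{-1/2}$. Finally, the substitution
$\alpha\mapsto\alpha-\psi^L$ transforms $b(t,\vartheta)$ to the function \eqref{b} with
$\beta_\iota=\tilde\beta_\iota e^{im^\iota\cdot\psi^L}$.

We see that $(z^L,\psi^L)$ satisfies \eqref{closed} with $\varpi$ replaced by $\varpi^L$, up
to errors which tend to zero in $L_1(0,T;h^+\times\R^P)$. Moreover,
$|(\varpi^L(z)-\varpi(z))z|_-\to0$ in $L_1(0,T)$ by dominated convergence, since
$|\varpi_n^L-\varpi_n|\le Cn$ and $z(t)\in\BB$. Now \eqref{diff}, \eqref{freq2} and the
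Gronwall lemma, applied to $|z^L-z|_-+|\psi^L-\psi|+|\dot\psi^L-\dot\psi|$, show that for large
$L$ the solution exists on $[0,T]$ and that $z^L\to z$ uniformly in $h^-$.

Fix $L$ such that $|z^L-z|_-\le\eta$ on $[0,T]$. Lemma~\ref{lA} provides a finite-gap function
$u$ with $\|S^tu-\Psi^{-1}(z^L(t))\|_{-1}\le3\eta$ for $0\le t\le T$. Then
$\|S^tu-\Psi^{-1}(z(t))\|_{-1}\le C_R\eta$. Together with Lemma~\ref{lS} this proves
Theorem~\ref{tM}. \qed

\section{Proof of Theorem \ref{tD}}\label{s6}

We use the spectral theory of the equation $-y''+uy=\la y$ with $u\in H_0^0$. Let
$\Delta(\la)=2\cos2\pi{\mathsf p}(\la)$ be its discriminant, where the quasimomentum
${\mathsf p}$ equals $\sqrt\la$ for $u=0$. Let $\GG_n$ be the $n$-th spectral gap, and let
$\gamma(\la)=\frac1{2\pi}\mathop{\rm arcosh}|\Delta(\la)/2|$ on the gaps. Denote by
${\mathsf y}(x,\la)$ the value at $x+2\pi$ of the solution with $y(x)=0$, $y'(x)=1$. Then
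\begin{equation}\label{act}
\begin{gathered}
I_n=\frac2\pi\int_{\GG_n}\gamma\,d\la,\qquad
H^*=-\frac8\pi\sum_nn\int_{\GG_n}\gamma^3\,d\la,\\
\nabla I_n(x)=\frac1{2\pi i}\oint\frac{{\mathsf y}(x,\la)}{\sin2\pi{\mathsf p}(\la)}\,d\la,
\end{gathered}
\end{equation}
where the contour goes counterclockwise around $\GG_n$. For the first and the last formulas
see \cite{KaP,KK}. They follow from the relations $I_n=-\frac1{\pi i}\oint{\mathsf p}\,d\la$ and
$\nabla\Delta=2\pi{\mathsf y}$. The second formula is due to Korotyaev and Kuksin \cite{KK}, see
also \cite{KMMT}. We need it only for finite-gap $u$.

\begin{lemma}\label{lH}
Let $v\in H_0^0$ and $|a|<\frac14$, and let $u_N\in H_0^0$ satisfy
$\p_x^{-1}u_N=\p_x^{-1}v+W_a+o(1)$ in $L_2$. Then for the potentials $u_N$ the following holds.

i) If $n=k_j$, then $I_n/n\to|a_j|^2$, \
$n^{-1}\int_{\GG_n}\gamma^3d\la\to\frac{3\pi}8|a_j|^4$, and
$\nabla I_n-2\Re(a_je^{inx})\to0$ uniformly.

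ii) If $n=n(N)\to\infty$ and $n\notin\{k_1,\dots,k_L\}$, then $I_n/n\to0$.

iii) If $\|v\|_0$ and $|a|$ are small enough, then for each fixed $n$ we have
$I_n\to I_n(v)$, and $\nabla I_n\to\nabla I_n(v)$ uniformly.
\end{lemma}

\begin{proof}
We use the standard fact that if the coefficients of a linear system of ordinary differential
equations converge weakly in $L_1$ on a segment, then its fundamental matrix converges uniformly.

In cases i) and ii) we may assume, passing to a subsequence, that either $n-k_j$ is constant for
some $j$, or $|n-k_j|\to\infty$ for all $j$. In the first case put $k=k_j$, $c=a_j$. In the second
put $k=n$, $c=0$. Let $\varphi=\p_x^{-1}u_N$ and $\la=\mu^2$, where $\mu=k/2+\zeta$ and $\zeta$ is
bounded. The vector ${\bf y}$ with the components
$e^{\mp ikx/2}\big(y\pm(y'-\varphi y)/(i\mu)\big)$ satisfies
$$
{\bf y}'=\begin{pmatrix}i\zeta&\varphi e^{-ikx}\\ \varphi e^{ikx}&-i\zeta\end{pmatrix}{\bf y}
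+O(\varphi^2/k)\,{\bf y}.
$$
By \eqref{sep} the coefficients converge weakly to the constant matrix
$$
{\cal A}=\begin{pmatrix}i\zeta&-ic\\ i\bar c&-i\zeta\end{pmatrix},\qquad
e^{2\pi{\cal A}}=\cos2\pi\varsigma+\frac{\sin2\pi\varsigma}\varsigma\,{\cal A},\qquad
\varsigma^2=\zeta^2-|c|^2 .
$$
Therefore, uniformly in $x$ and in bounded $\zeta$,
\begin{equation}\label{dirac}
\begin{aligned}
(-1)^k\Delta&=2\cos2\pi\varsigma+o(1),\\
(-1)^k\mu\,{\mathsf y}&=\frac{\sin2\pi\varsigma}\varsigma\big(\zeta+\Re(ce^{ikx})\big)+o(1).
\end{aligned}
\end{equation}
The same holds for the potentials $\tau u_N$, with $c$ replaced by $\tau c$, uniformly in
$\tau\in[0,1]$. Since $|c|<\frac14$, the limit of $\Delta^2-4$ has no zeros on the circle
$|\mu-n/2|=\frac14$. By continuity in $\tau$, for large $N$ this circle surrounds the gap $\GG_n$ and
no other gap. On its real diameter, $\gamma$ (extended by zero to the bands) converges uniformly to
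$\max(|c|^2-\zeta^2,0)^{1/2}$, and $d\la=(n+O(1))\,d\zeta$. This gives ii) and the first two
assertions of i).

In case i), continuity in $\tau$ also shows that on the circle
$(-1)^k\sin2\pi{\mathsf p}\to\sin2\pi\varsigma$, with the branch
$\varsigma=\zeta(1-|c|^2\zeta^{-2})^{1/2}$. So by \eqref{act} and \eqref{dirac},
$$
\nabla I_n=\frac1{\pi i}\oint_{|\zeta|=1/4}\frac{\zeta+\Re(ce^{ikx})}\varsigma\,d\zeta+o(1)
=2\Re(ce^{ikx})+o(1).
$$

In case iii) let $W=\p_x^{-1}(u_N-v)$ and $\tilde y=y'-Wy$. Then
$$
y'=Wy+\tilde y,\qquad\tilde y'=(v-\la-W^2)y-W\tilde y .
$$
By \eqref{sep}, $W\to0$ and $W^2\to2|a|^2$ weakly in $L_1$. So $\Delta$ and ${\mathsf y}$ converge,
uniformly for bounded $\la$, to the corresponding functions for the potential $v-2|a|^2$. If $v$ and
$a$ are small, then the circle $|\sqrt\la-n/2|=\frac14$ isolates the $n$-th gap for all potentials
$\tau v-2\tau^2|a|^2$, $\tau\in[0,1]$. As before, for large $N$ it isolates the $n$-th gap of $u_N$.
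The integrals \eqref{act} do not change under a shift of $\la$, and iii) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tD}]
i) Fix $M$. For small $(z,a)\in\C^M\times\C^L$ put $u_N=\Psi^{-1}(z)+\p_xW_a$ and
$$
{\cal R}_N(z,a)=\Psi(u_N)-z-Ea .
$$
We claim that ${\cal R}_N\to0$ in $h^-$. As functions of $z,\bar z,a,\bar a$, these maps are
holomorphic and uniformly bounded in a fixed complex neighbourhood of the origin. So in a smaller
neighbourhood ${\cal R}_N$ differs from its Taylor polynomial of degree $s$ by at most $C2^{-s}$.
Since $\Psi$ commutes with translations, each monomial contributes to at most one component of
${\cal R}_N$. Hence the number of non-zero components of the Taylor polynomial is bounded uniformly in
$N$. So it suffices to prove that $n^{-1/2}({\cal R}_N)_n\to0$ along any sequence $n=n(N)$.

If $n\to\infty$ and $n\notin\{k_j\}$, this is Lemma~\ref{lH}~ii). It remains to consider the cases when
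$n$ is constant and when $n=k_j$. Denote $\xi=n^{-1/2}z_n$ in the first case and $\xi=a_j$ in the
second. Let $\Phi(z,a)$ be any limit point of the normal family $n^{-1/2}\Psi_n(u_N)$. We have to show
that $\Phi=\xi$.

By Lemma~\ref{lH}, $|\Phi|=|\xi|$. This settles the case of a constant $n>M$. Next, let $\p$ be the
derivative with respect to the argument of one of the variables $z_1,\dots,z_M,a_1,\dots,a_L$, and let
$n'$ be the number of the corresponding mode. Then $\p u_N$ equals either
$\p_x\nabla I_{n'}(\Psi^{-1}(z))$ or $2\p_x\Re(a_{j'}e^{in'x})$, where $n'=k_{j'}$. In both cases
Lemma~\ref{lH} gives
$$
\p u_N=\p_x\nabla I_{n'}(u_N)+o(1)\quad\text{in }H_0^{-1}.
$$
The map $\Psi$ transforms the vector field $\p_x\nabla I_{n'}$ to the rotation of the $n'$-th
coordinate. Therefore $\p\Phi=i\Phi$ if $n'=n$, and $\p\Phi=0$ otherwise. It follows that
$\Phi=\xi\Phi_0$, where $\Phi_0$ is a power series in the squared moduli of the variables, and
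$|\Phi_0|=1$. The form of $d\Psi(0)$ shows that $\Phi_0(0)=1$. By Theorem~\ref{tK}~ii) and the inverse
function theorem, small real sequences correspond to even functions. So for real $z$ and $a$ the function
$u_N$ is even and $\Phi$ is real. Hence $\Phi_0$ is real, and so $\Phi_0\equiv1$. The claim is proved.

Since $\Psi^{-1}$ is Lipschitz near the origin, the maps $\phi(z+Ea)-\phi(z)-W_a$ tend to zero for small
$(z,a)\in\C^M\times\C^L$. By Lemma~\ref{lB} they are holomorphic and uniformly bounded in a complex
neighbourhood of $\OO\times\{|a|<\delta/2\}$ of a fixed width. The Vitali theorem, applied on the lines
$t\mapsto(tz,ta)$, gives the convergence at all points where $z$ has finite support. Such points are dense
and the maps are uniformly Lipschitz. So the convergence is uniform on compact sets. The second derivatives
are uniformly bounded, so the first derivatives in any fixed direction converge as well.

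ii) By i), the finite-gap potentials $u_N=\Psi^{-1}(E\sqrt J\,)$ satisfy the assumption of Lemma~\ref{lH}
with $v=0$ and $a=\sqrt J$. Their only open gaps are $\GG_{k_1},\dots,\GG_{k_L}$. So by \eqref{act} and
Lemma~\ref{lH}~i), the functions
$$
{\cal H}_N(J)=N^{-2}\Big(H^*(u_N)+3\sum_jk_j^2J_j^2\Big)
$$
tend to zero pointwise. Since $I_{k_j}=k_jJ_j$, we have
$$
\frac{\p{\cal H}_N}{\p J_j}=\frac{k_j}N\cdot\frac{\om^*_{k_j}(E\sqrt J\,)+6k_jJ_j}N .
$$
By Lemma~\ref{lB} these functions and all their derivatives are locally bounded, uniformly in $N$. Hence
${\cal H}_N\to0$ locally uniformly with all derivatives, and ii) follows.
\end{proof}

\end{document}
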